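# Bounded integer programming with $m$ constraints in time $2^{O(m\log^2 m)}\Delta^{O(m)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for integer programs with $m$ constraints, coefficients bounded by $\Delta$, arbitrary variable bounds and arbitrary linear costs. Up to a polynomial in the input length, it runs in time $2^{O(m\log^2(2m))}\Delta^{O(m)}$. For $0/1$ matrices the best previous bound was $2^{O(m^2\log m)}$. This refutes the ILP Hypothesis of Rohwedder and Węgrzycki. The algorithm also minimizes $g(Wx)+c^\top x$ over the integer points of a box for convex $g$. In that case it removes both the factor $n^m$ and the quadratic exponent from the bound of Dadush, Léonard, Rohwedder and Verschae.

## 1. Introduction

Let $W\in\mathbb Z^{m\times n}$ have entries of absolute value at most an integer $\Delta\ge1$. Let $c\in\mathbb Q^n$ and $\ell,u\in\mathbb Z^n$. We study

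$$\min\{c^\top x: Wx=b,\ \ell\le x\le u,\ x\in\mathbb Z^n\}\tag{1}$$

and its generalization

$$\min\{g(Wx)+c^\top x:\ \ell\le x\le u,\ x\in\mathbb Z^n\},\tag{2}$$

where $g:\mathbb R^m\to\mathbb R\cup\{\infty\}$ is convex.

### Previous results

We omit factors polynomial in the input length.

- Eisenbrand and Weismantel [EW] solve (1) in time $(m\Delta)^{O(m^2)}$. Without upper bounds, time $(m\Delta)^{O(m)}$ suffices [EW, JR].
- Dadush, Léonard, Rohwedder and Verschae [DLRV] solve (2) in time $n^m(m\Delta)^{O(m^2)}$. They ask whether $n^m$ can be removed, at least for convex $g$, and whether the exponent $m^2$ is necessary.
- Rohwedder and Węgrzycki [RW] formulate the *ILP Hypothesis*: for $\Delta=O(1)$ and every $\varepsilon>0$, feasibility of (1) cannot be decided in time $2^{O(m^{2-\varepsilon})}$. They prove it equivalent to the same statement for four other problems, listed in Corollary C.
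- Chen, Mao and Zhang solve (1) in time $O_{m,\varepsilon}(\Delta^{2m+\varepsilon})$ for each **fixed** $m$ [CMZ1], and then lower the exponent slightly below $2m$ [CMZ2]. These statements leave the dependence on $m$ unspecified, so they give no improvement for $0/1$ matrices.
- Dhar, Randolph and Węgrzycki [DRW] obtain randomized time $(m\Delta)^{O(m)}$ for (2) when $g$ is the indicator of an explicit polyhedron and the variables have no upper bounds.

There are also recent fixed-parameter algorithms for related block-structured programs, based on periodic convexity of value functions [Lig, Kou]. Our concern is the quantitative dependence on $m$.

### New results

Logarithms are binary. Write
$$T(m,\Delta)=2^{O(m\log^2(2m))}\,\Delta^{O(m)}.$$
Call $P\subseteq\mathbb R^m\times\mathbb R$ *down-closed* if $(y,\tau)\in P$ and $\tau'\le\tau$ imply $(y,\tau')\in P$.

**Theorem A.** *Let $P$ be a down-closed rational polyhedron. Suppose it is given by a separation oracle and a bound $\varphi$ on the encoding length of each inequality in some description of it. There is a deterministic algorithm that finds $x\in\mathbb Z^n$ with*
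$$\ell\le x\le u,\qquad (Wx,c^\top x)\in P,$$
*or reports that none exists. Its running time, including the number of oracle calls, is $T(m,\Delta)\,\mathsf S^{O(1)}$, where $\mathsf S$ is $\varphi$ plus the input length. All implied constants are absolute.*

**Corollary B.** *Problem (1) can be solved in time $T(m,\Delta)\,\mathsf S^{O(1)}$. The same holds for the mixed-integer program*
$$\min\{c^\top x+\hat c^\top z:\ Wx+\hat Wz=b,\ \ell\le x\le u,\ x\in\mathbb Z^n,\ z\in\hat P\},$$
*where the rational matrix $\hat W$ and the explicit rational polytope $\hat P$ are arbitrary.*

**Corollary C.** *The ILP Hypothesis is false. Each of the following can be solved in time $2^{O(m\log^2(2m))}\mathsf S^{O(1)}$: binary Closest String with $m$ strings, Discrepancy Minimization with $m$ sets, and weighted Set Multi-Cover and Set Multi-Packing on $m$ elements.*

**Corollary D.** *Let $\mathcal B$ be the set of integer points in the smallest box containing $W[\ell,u]$. Let $g$ be convex, with its finite values on $\mathcal B$ rational of encoding length at most $\varphi$. Suppose an oracle solves $\min_{y\in\mathcal B}(g(y)+\pi^\top y)$ for rational $\pi$. Then (2) can be solved with $T(m,\Delta)\,\mathsf S^{O(1)}$ time and oracle calls.*

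As in the convex case of [DLRV], this oracle is a convex integer program in only $m$ variables.

The exponent in $T$ is within a factor $O(\log(2m))$ of the best known exponent without upper bounds. It is within a constant factor when $\Delta\ge m^{\log m}$. For comparison, time $2^{o(m\log m)}$ for $\Delta=1$ would yield a $2^{o(k)}$ algorithm for 3-SAT on $k$ variables [KPW].

We do not reach $(m\Delta)^{O(m)}$ for all $\Delta$, and we do not treat the nonconvex $g$ allowed in [DLRV]. For fixed $m$, the exponent of $\Delta$ in [CMZ1, CMZ2] is smaller than ours by a constant factor.

### Method and credit

A set of variables that moves little in the linear relaxation can be *frozen*. This means replacing it, by dynamic programming, with a table of its possible contributions and their least costs. If the remaining variables are flexible enough and generate their lattice efficiently, a fractional solution can be rounded without loss. Otherwise we freeze more variables, add a row, or branch.

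There may be $\Omega(m)$ rounds of freezing, so branching on every table entry in every round would cost $2^{\Omega(m^2)}$. Three devices keep the dependence on $m$ small.

1. We relax the table to its convex hull. We split it only when it is spread out relative to the flexibility of the other variables. Such splits do not increase our potential.
2. We choose how much to freeze among logarithmically many scales. At some scale, the growth of the table is paid for by a loss of lattice points in the hull of the remaining columns. This is the source of the extra logarithm.
3. We detect arithmetic obstructions by characters of Gomory's group [Gom]. This loses only polynomial factors and needs no Freiman-type structure theorem.

Several ingredients appear for fixed $m$ in [CMZ1]: a cheap reserve of items that repairs rounding errors, exact tables for exceptional items, added thin coordinates, and lattice-point potentials. We also use Lenstra's branching [Len], ball growing as in [Awe], and the maximal dissociated sets and Ruzsa covering argument of additive combinatorics [TV].

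## 2. Tools and parameters

Besides elementary lattice computations, we use three published results.

- **(T1)** For rational polyhedra of known facet or vertex complexity, separation and linear optimization are polynomially equivalent. With either oracle one can compute the affine hull. For a $k$-dimensional polytope $Y$ with $k\ge1$, one can also compute a point $y_0$ and a centred ellipsoid $E$ with $y_0+E\subseteq Y\subseteq y_0+2k^{3/2}E$ [GLS, Chapters 4 and 6].
- **(T2)** Shortest and closest vectors in a rational lattice of rank $k$, for a rational positive definite form, can be found in time $k^{O(k)}$ times a polynomial [Kan].
- **(T3)** The covering radius of a Euclidean lattice of rank $k$, multiplied by the length of a shortest nonzero dual vector, is at most $k$ [Ban].

After translating and deleting fixed variables, we assume $\ell=0$ and $u_i\ge1$ for all $i$.

Let $q$ be the least power of two with $q\ge c_0m^2\log(2\Delta)$, where $c_0$ is a large absolute constant. Put
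$$d=2m,\qquad h=\log q,\qquad \delta=\frac1{q\Delta},\qquad \kappa=q^7\Delta^2,\qquad \rho=2\kappa q^2,$$
$$s_j=\kappa^2q^{5+8j}\quad(0\le j\le h),\qquad L=s_h,\qquad N=(3qL\Delta)^d.$$

We have $\log N=O(m(\log^2q+\log\Delta))$, with an implied constant independent of $c_0$. So we can fix $c_0$ such that
$$q\ge4m^2,\qquad q\ge20\log N\ge20d.\tag{3}$$
Since $\log^2q=O(\log^2(2m)+\log\Delta)$, every fixed power of $N$ is of the form $T(m,\Delta)$. We call a computation **fast** if it takes time $(N\mathsf S)^{O(1)}$. Encoding lengths are checked in Section 8.

## 3. Lattices of columns

Let $A$ be a rational matrix with columns $a_i$, $i\in J$. For $I\subseteq J$, let $\Lambda_I$ be the lattice generated by the columns in $I$, and let
$$C_I=\operatorname{conv}\bigl(\{0\}\cup\{\pm a_i:i\in I\}\bigr).$$
A *basis* of $I$ is a subset $B\subseteq I$ whose columns form a linear basis of $\operatorname{span}\Lambda_I$. Let $\operatorname{ind}(I)$ be the maximum of the index $[\Lambda_I:\Lambda_B]$ over all bases $B$ of $I$.

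Call $A$ **admissible** if it has $m+e$ rows for some $e\ge0$, and

- its entries lie in $[-\Delta,\Delta]$;
- every nonzero vector of $\Lambda_J$ has maximum norm at least $1$;
- $\operatorname{ind}(J)\le(m\Delta)^m(2m\Delta)^{-e}$.

An index is at least $1$, so the last condition forces $e<m$. Thus an admissible matrix has fewer than $d$ rows.

A set of indices is *dissociated* if its subsets have pairwise distinct column sums.

**Lemma 1.** *The matrix $W$ is admissible, and deleting columns preserves admissibility. If $A$ is admissible and $I\subseteq J$, the following hold.*

*(a) One can find fast a basis $B(I)$ in which every column of $I$ has all coordinates in $[-1,1]$.*

*(b) The set $\Lambda_I\cap qLC_I$ has at most $N$ elements and can be listed fast.*

*(c) An inclusion-maximal dissociated set $D\subseteq I$ can be found fast. It has $|D|<q$, and every column of $I$ is a difference of two subset sums of $D$.*

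*Proof.* For a basis of $W$ with $r$ columns, choose $r$ rows on which it is nonsingular. Projection to these rows is injective on the column span and maps the column lattice into $\mathbb Z^r$. So the index is at most the absolute value of an $r\times r$ minor, which is at most $(m\Delta)^m$.

For deletion, extend a basis $B$ of $I$ to a basis $B'$ of $J$. Since $\Lambda_{B'}\cap\operatorname{span}\Lambda_B=\Lambda_B$, the map $\Lambda_I/\Lambda_B\to\Lambda_J/\Lambda_{B'}$ is injective. Hence $\operatorname{ind}(I)\le\operatorname{ind}(J)$. The other conditions are inherited.

(a) While some column has a coordinate of absolute value greater than $1$, exchange it into the basis at that coordinate. Each exchange increases the index, which is an integer at most $N$.

(b) The points lie in a cube of radius $qL\Delta$, and each half-open unit cube contains at most one. To list them, enumerate the cosets of $\Lambda_{B(I)}$ in $\Lambda_I$. In each coset, test the points with basis coordinates in $[-qL,qL]$ by linear programming.

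(c) A dissociated set of size $q$ would give $2^q\le N$ by (b), contradicting (3). Build $D$ greedily, keeping a list of its subset sums. For $i\in I\setminus D$, two distinct subsets of $D\cup\{i\}$ have equal sums, and exactly one of them contains $i$. This expresses $a_i$ as required. For $i\in D$ the claim is trivial. ∎

Write $\|\theta\|$ for the distance from $\theta$ to the nearest integer. A **small character of $I$** is a nonzero homomorphism $\chi:\Lambda_I\to\mathbb R/\mathbb Z$ that vanishes on $\Lambda_{B(I)}$ and has $\|\chi(a_i)\|\le\delta$ for all $i\in I$. The group $G=\Lambda_I/\Lambda_{B(I)}$ has at most $(m\Delta)^m$ characters, so we can test them all fast.

**Lemma 2.** *Let $A$ be admissible and $I\subseteq J$.*

*(a) If $I$ has no small character, every $w\in\Lambda_I\cap q^2C_I$ is a signed sum of at most $\kappa$ columns of $I$, with repetition allowed. Such a sum can be found fast.*

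*(b) If $\chi$ is a small character of $I$, let $\phi_i\in[-\delta,\delta]$ represent $\chi(a_i)$. Then the matrix with columns $(a_i,\phi_i)$, $i\in I$, is admissible.*

*Proof.* (a) Take $D$ from Lemma 1(c). Every nonzero character $\chi$ of $G$ has $\|\chi(a_i)\|>\delta$ for some $i\in I$. It therefore has $\|\chi(a_i)\|>\delta/q$ for some $i\in D$.

Let $\zeta=\sum_{i\in D}n_ia_i$, where the $n_i$ are independent binomial variables with parameters $M=q^3\delta^{-2}$ and $1/2$. Since $|\cos\pi\theta|\le\exp(-\|\theta\|^2)$, every nonzero $\chi$ satisfies
$$\left|\mathbb E\exp(2\pi\mathrm i\,\chi(\zeta))\right|=\prod_{i\in D}|\cos\pi\chi(a_i)|^M\le\exp(-q)<\frac1{|G|}.$$
By Fourier inversion, $\zeta$ takes every value in $G$ with positive probability.

Thus $w$ is congruent modulo $\Lambda_{B(I)}$ to a sum of at most $qM=q^6\Delta^2$ columns. Breadth-first search in $G$ finds such a sum. The difference has integer basis coordinates of absolute value at most $q^2+q^6\Delta^2$. In total we use at most $(2d+1)q^6\Delta^2\le\kappa$ columns.

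(b) Let $\tilde\Lambda$ be the new lattice. Its elements $(w,\theta)$ satisfy $\theta\equiv\chi(w)\pmod1$, so its nonzero elements have maximum norm at least $1$.

Let $r$ be the rank of $\Lambda_I$. The new row is nonzero and vanishes on $B(I)$, so $\tilde\Lambda$ has rank $r+1$. The projection $\tilde\Lambda\to\Lambda_I$ is onto, with kernel $\{0\}\times k\mathbb Z$ for an integer $k\ge1$.

Normalize volume so that $\Lambda_I$ has covolume $1$. Then $\tilde\Lambda$ has covolume $k$. Expanding along the last row, any $r+1$ new columns have determinant at most $(r+1)\delta\operatorname{ind}(I)$ in absolute value. Finally, $(r+1)\delta\le d\delta\le1/(2m\Delta)$ by (3). ∎

## 4. Nodes and their potential

A **node** consists of:

- a set $J\subseteq[n]$ and an admissible matrix $A$ with columns indexed by $J$;
- a finite set $F\subseteq\mathbb Q^{m+e}$ of *offsets*, each with a cost $f(v)$;
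- a rational affine subspace $H\subseteq\mathbb R^{m+e}$;
- a counter $t$, the number of freezing steps so far.

At a node, $c$ and $u$ are restricted to $J$, and we write $\Lambda=\Lambda_J$ and $C=C_J$.

Let $p=(\lambda,x)$, where $\lambda$ is a probability vector on $F$ and $x\in[0,u]$. Put
$$y(p)=\sum_v\lambda_vv+Ax,\qquad \tau(p)=\sum_v\lambda_vf(v)+c^\top x.$$
The **relaxation** $Q$ is the polytope of all such $p$ with
$$y(p)\in H,\qquad (y_1(p),\dots,y_m(p),\tau(p))\in P.$$
A **solution** is a point of $Q$ with $x$ integral and $\lambda$ concentrated on one offset $v$. We write it as $(v,x)$.

The root has $J=[n]$, $A=W$, $F=\{0\}$, $f(0)=0$, $H=\mathbb R^m$ and $t=0$. Its solutions are the vectors sought in Theorem A.

We say that a node is **replaced** by a list of children if two conditions hold. First, any solution of a child can be converted fast into a solution of the node. Second, if the node has a solution, then some child has one. Nodes with empty relaxation are discarded at once, and all estimates below concern the other nodes.

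Define
$$Y=y(Q),\qquad \Omega=\{z\in\mathbb R^J:\ x\pm z\in[0,u]\text{ for some }(\lambda,x)\in Q\},\qquad Z=A\Omega.$$
The polytope $\Omega$ is closed under changing the signs of coordinates and under decreasing their absolute values. For $X\subseteq J$ let
$$\omega(X)=\max_{z\in\Omega}\|z_X\|_1.$$

The potential $\Phi$ of the node is defined by
$$K=q^{-5}Z\cap LC,\qquad U=\Lambda\cap(q-t)K,\qquad \Psi=|\Lambda\cap(q-t)LC|,$$
$$\Phi=|F+U|^2\,\Psi^4.$$
Scalar multiples of sets denote dilations, and sums of sets are Minkowski sums.

In Sections 5–7 we assume that the node being processed satisfies
$$t\le q/2,\qquad |F+U|\le N^7.\tag{4}$$
Section 8 verifies this by induction. Under (4), linear optimization over $Q$, $Y$, $\Omega$ and $Z$ is fast by (T1). The finite sets above can be listed fast by Lemma 1(b).

**Lemma 3.** *(a) For every $s>0$, we have $\omega(\{i:sa_i\notin Z\})\le ds$.*

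*(b) For every $X\subseteq J$, one can find fast $\bar\xi\in\mathbb Z^X$ such that $\|x_X-\bar\xi\|_1\le3\omega(X)$ for all $(\lambda,x)\in Q$.*

*Proof.* (a) Choose a basis $b_1,\dots,b_r\in Z$ of $\operatorname{span}Z$ with maximum absolute determinant. By Cramer's rule, its coordinate functionals $\psi_k$ satisfy $|\psi_k|\le1$ on $Z$.

Fix $z\in\Omega$. If $z_i\ne0$, then $a_i\in\operatorname{span}Z$. If also $sa_i\notin Z$, then $\sum_k|\psi_k(a_i)|>1/s$, because $Z\supseteq\operatorname{conv}\{\pm b_k\}$. On the other hand, changing the signs of $z$ shows that
$$\sum_{i:z_i\ne0}|z_i|\,|\psi_k(a_i)|\le1$$
for every $k$. Summing over $k$ proves the claim.

(b) Choose any $(\lambda^0,x^0)\in Q$. Let $\bar\xi_i$ be the nearer of $0$ and $u_i$ to $x_i^0$. Then $\|x^0_X-\bar\xi\|_1\le\omega(X)$. For any $(\lambda,x)\in Q$, the midpoint of the two points witnesses $(x-x^0)/2\in\Omega$. So $\|x_X-x_X^0\|_1\le2\omega(X)$. ∎

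## 5. Splitting

Call a node **localized** if
$$F-F\subseteq\Lambda\cap2q^{-3}Z.\tag{5}$$

**Lemma 4.** *A node that is not localized can be replaced fast by two children, obtained by partitioning $F$ into nonempty parts, whose potentials sum to at most $\Phi$.*

*Proof.* Any partition gives a valid replacement. Restricting $F$ leaves $\Psi$ unchanged and can only shrink $Q$, $Z$ and $U$. So it suffices to find a partition with
$$|F^-+U|^2+|F^++U|^2\le|F+U|^2.\tag{6}$$

Join $v,v'\in F$ by an edge if $v+U$ meets $v'+U$. Adjacent offsets differ by an element of $\Lambda\cap2qK$. If this graph were connected with diameter at most $q$, then $F-F\subseteq\Lambda\cap2q^2K$, which implies (5). If it is disconnected, split off one component. Then $F^-+U$ and $F^++U$ are disjoint, and (6) holds.

Otherwise there are breadth-first layers $F_0,\dots,F_k$ with $k>q$. The sets $F_i+U$ and $F_j+U$ are disjoint when $|i-j|\ge2$. Hence the nonempty sets
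$$I_j=(F_j+U)\cap(F_{j+1}+U),\qquad 0\le j<k,$$
are pairwise disjoint.

At most $1+\log|F+U|$ indices satisfy $|I_j|>\sum_{i<j}|I_i|$, since each one more than doubles the prefix sum. The same bound holds for suffix sums. By (3) and (4), some $j$ has $|I_j|$ at most both sums.

Let $F^-$ be the union of the layers up to $j$, and let $F^+$ be the rest. The sets $F^-+U$ and $F^++U$ share $\gamma=|I_j|$ points. Let $\alpha$ and $\alpha'$ count the points belonging only to the first and only to the second. Then $\alpha,\alpha'\ge\gamma$, so
$$(\alpha+\gamma)^2+(\alpha'+\gamma)^2\le(\alpha+\alpha'+\gamma)^2.$$
This is (6). ∎

## 6. Freezing and lifting

### Candidate sets

**Prices.** Let $\beta=\max\{c^\top z:z\in\Omega,\ Az=0\}\ge0$. By linear programming duality,
$$\beta=\min_\pi\max_{z\in\Omega}(c-A^\top\pi)^\top z.$$
Compute a minimizer $\pi$ using (T1), and put $\bar c=c-A^\top\pi$. Changing signs gives
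$$\sum_i|\bar c_i|\,|z_i|\le\beta\qquad\text{for all }z\in\Omega.\tag{7}$$
Call $i$ *cheap* if $|\bar c_i|\le\beta/s_0$, and *expensive* otherwise. By (7), the set of expensive indices has $\omega\le s_0$. This also holds when $\beta=0$, since every $z\in\Omega$ then vanishes on that set.

**Reserve.** For $k=1,\dots,2\kappa q$ in turn, choose a maximal dissociated set $D_k$ among the cheap indices $i$ that occur in fewer than $u_i$ of $D_1,\dots,D_{k-1}$. Let $\mu_i$ be the number of chosen sets containing $i$. Then
$$0\le\mu\le u,\qquad\|\mu\|_1\le\rho,$$
and $\mu$ is supported on cheap indices. Call $i$ *exhausted* if $\mu_i=u_i$. The set of exhausted indices has $\omega\le\rho\le s_0$.

**Scales.** For $0\le j\le h$, put
$$X_j=\{i\in J:\ i\text{ is expensive, or }i\text{ is exhausted, or }s_ja_i\notin Z\}.$$
These sets increase with $j$. Write $J_j=J\setminus X_j$, $\Lambda_j=\Lambda_{J_j}$ and $C_j=C_{J_j}$. The definition and Lemma 3(a) give
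$$s_jC_j\subseteq Z,\qquad 3\omega(X_j)\le3(d+2)s_j\le qs_j.\tag{8}$$
Finally, let
$$R_j=\frac{\Psi}{|\Lambda_j\cap(q-t-1)LC_j|}.$$
Then $1\le R_0\le\dots\le R_h\le N$. Freezing $X_j$ will divide $\Psi$ by $R_j$. All these objects can be computed fast.

**Lemma 5.** *Let $S\subseteq\Lambda\cap LC$. Suppose no difference of distinct elements of $S$ lies in $\Lambda_j\cap2qLC_j$. Then $|S|\le R_j$. In particular, if $R_0<2$, then $\Lambda_0=\Lambda$ and $C\subseteq2qC_0$.*

*Proof.* The translates of $\Lambda_j\cap(q-t-1)LC_j$ by the elements of $S$ are disjoint subsets of $\Lambda\cap(q-t)LC$. This proves the first claim. If some column $a_i$ lies outside $\Lambda_0$, apply it to $S=\{0,a_i\}$. If some column lies outside $2qC_0$, apply it to $S=\{0,La_i\}$. Either case gives $R_0\ge2$. ∎

### Freezing

**Lemma 6.** *A node can be replaced fast by one child whose matrix is $A_{J_j}$ for some $j$, whose counter is $t+1$, and which satisfies*
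$$Y'\subseteq Y,\qquad \Psi'\le\Psi/R_0,\qquad \Phi'\le4\Phi.$$

*Proof.* **Choosing the scale.** There is $j<h$ with
$$R_{j+1}\le2R_j^2.\tag{9}$$
Otherwise $2R_{j+1}>(2R_j)^2$ for all $j<h$, which gives $2R_h>2^{2^h}=2^q>2N$. Fix such a $j$, and put $X=X_j$ and $\sigma=qs_j$. Note that $L/\sigma$ is an integer and is at least $2$.

**The child.** Take $\bar\xi$ from Lemma 3(b). Consider the integer vectors $\xi\in[0,u_X]$ with $\|\xi-\bar\xi\|_1\le\sigma$. By (8), they include $x_X$ for every solution $(v,x)$.

Let $\Sigma\subseteq\Lambda\cap\sigma C$ be the set of their values $A_X(\xi-\bar\xi)$. For each value we compute a cheapest $\xi$ by dynamic programming over the indices of $X$. A state records the partial vector sum and the $\ell_1$-distance used. There are at most $(\sigma+1)N$ states per index, so this is fast.

The child keeps $H$ and has offsets
$$F'=F+A_X\bar\xi+\Sigma.$$
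The cost of $v'\in F'$ is the least value of $f(v)+c_X^\top\xi$ over these $\xi$ and $v\in F$ with $v+A_X\xi=v'$. We store a minimizing pair.

A solution of the parent gives a solution of the child with the same $y$ and no larger $\tau$. Here we use that $P$ is down-closed.

Conversely, averaging the stored pairs maps each point of $Q'$ to a point of $Q$ with the same $y$, $\tau$ and $x_{J_j}$. This map sends solutions to solutions. So the replacement is valid, and $Y'\subseteq Y$, $Z'\subseteq Z$ and $K'\subseteq K$. Also $\Psi'=\Psi/R_j\le\Psi/R_0$.

**The potential.** Let $S\subseteq\Sigma$ be maximal subject to distinct elements having difference outside $K$. Then $\Sigma\subseteq S+(\Lambda\cap K)$. Since $(\Lambda\cap K)+U'\subseteq U$, we obtain
$$|F'+U'|\le|S|\,|F+U|.$$

Let $w,w'\in S$ be distinct. Their difference lies in $2\sigma C\subseteq LC$, so it must lie outside $q^{-5}Z$. By (8),
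$$q^{-5}Z\supseteq q^{-5}s_{j+1}C_{j+1}=q^2\sigma C_{j+1}.$$
Thus $(L/\sigma)S$ is a subset of $\Lambda\cap LC$ whose nonzero differences avoid $q^2LC_{j+1}$. Lemma 5 and (9) give $|S|\le R_{j+1}\le2R_j^2$. Therefore
$$\Phi'\le(2R_j^2)^2\,|F+U|^2\,(\Psi/R_j)^4=4\Phi.\qquad∎$$

### Lifting

**Lemma 7.** *Suppose $J_0$ has a small character. Then the child from Lemma 6 can be replaced fast by a node with one more row and the same counter. This multiplies $\Psi$ by at most $3L$ and $\Phi$ by at most $(3L)^6$. It increases $\dim Y$ by at most one.*

*Proof.* Let $\chi$ be the character. Append to each column the coordinate $\phi_i$ from Lemma 2(b). That lemma, followed by deletion of the columns in $J_0\setminus J_j$, shows that the new matrix is admissible.

Fix one representative of each coset of $\Lambda_0$ that meets $F'$. If $v\in F'$ has representative $\hat v$, append to $v$ the number in $[0,1)$ congruent to $\chi(v-\hat v)$. Replace $H$ by $H\times\mathbb R$.

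The new coordinate is unconstrained, so the relaxation, its solutions and $\Omega$ do not change. The new $Y$ projects onto the old one, which gives the claim about dimension.

Now consider the new set $F+U$ and the new set counted by $\Psi$. Deleting the last coordinate maps each into its old counterpart. In both sets, the last coordinate lies in $[-L,L+1]$, because $qL\delta\le L$. It is also determined modulo $1$ by the vector $w$ of the other coordinates. In the first set it is $\chi(w-\hat w)$, where $\hat w$ represents the coset of $w$. In the second it is $\chi(w)$. So each set grows by a factor of at most $2L+2\le3L$. ∎

## 7. Rounding or slicing

**Lemma 8.** *Suppose the node is localized, $R_0<2$, and $J_0$ has no small character. Then one can fast either find a solution, or replace the node by at most $L$ children, possibly none. Each child is obtained by adding one equation to $H$, and satisfies $\dim Y'<\dim Y$ and $\Phi'\le\Phi$.*

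*Proof.* By Lemma 5, $\Lambda\cap dC\subseteq\Lambda_0\cap q^2C_0$. By Lemma 2(a), every vector of $\Lambda\cap dC$ is therefore a signed sum of at most $\kappa$ columns of $J_0$. In particular, $C\subseteq\kappa C_0$. Put $\varepsilon=2q^{-3}$. From (8) we get
$$\rho C\subseteq(\rho\kappa/s_0)Z=\varepsilon Z.\tag{10}$$

**Step 1: the reserve repairs small errors.** We construct an integer vector $o\in[0,\mu]$ with the following property:
$$\text{for each }w\in\Lambda\cap dC\text{ there is an integer }o'\in[0,\mu]\text{ with }A(o'-o)=w.\tag{11}$$

Let $D$ be a maximal dissociated subset of $J_0$. By Lemma 1(c), each such $w$ equals $\sum_{i\in D}n_ia_i$ for integers with $|n_i|\le\kappa$.

Assign $2\kappa$ of the sets $D_k$ to each $i\in D$, using each $k$ at most once. An index $i\in D$ is cheap and not exhausted, so it was eligible for every $D_k$. Hence each set assigned to $i$ has an "on" subset and an "off" subset whose column sums differ by $a_i$.

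For each $i\in D$, put $\kappa$ of its sets in each state. Let $o$ be the sum of the indicator vectors of the selected subsets. Switching $|n_i|$ of the sets assigned to $i$, in the appropriate direction, produces $o'$. This proves (11), and the construction is fast.

**Step 2: find a flexible point with a lattice image, or slice.** Let $r=\dim Z<d$. Find $z^1,\dots,z^r\in\Omega$ such that every point of $Z$ is a combination of $Az^1,\dots,Az^r$ with coefficients in $[-2,2]$. To do so, start from linearly independent vertices of $Z$, and exchange one whenever this more than doubles the absolute determinant. Each test is a linear optimization, and the number of exchanges is polynomial in the vertex encoding length.

Also choose $z^0\in\Omega$ with $Az^0=0$ and $\bar c^\top z^0=-\beta$. For $0\le k\le r$, let $p^k\in Q$ witness $z^k\in\Omega$. Let $\bar p$ be the average of these witnesses, and put
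$$Y^*=\tfrac12\bigl(y(\bar p)+Y\bigr),\qquad \Gamma=(F+\Lambda)\cap\operatorname{aff}Y.$$

Every solution has its image $y$ in $\Gamma$. If $\Gamma$ is empty, we return no children.

By (5), $F+\Lambda$ is a single coset of $\Lambda$, and its affine hull contains $Y$. All data are rational, so a nonempty $\Gamma$ is a translate of a lattice of rank $\dim Y$. If $\dim Y=0$, its single point lies in $Y^*$.

If $\dim Y\ge1$, apply (T1) to $Y^*$. By (T2), find a point of $\Gamma$ closest to $y_0$ in the norm with unit ball $E$. If its distance is at most $1$, it lies in $Y^*$.

Otherwise the covering radius exceeds $1$. By (T2) and (T3), we find a nonzero dual lattice vector of length at most $d$. It defines a nonconstant affine function $\psi$ on $\operatorname{aff}Y$ that is integral on $\Gamma$. This function varies by at most $4d^{5/2}$ on $Y^*$, and hence by at most $8d^{5/2}$ on $Y$.

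In this case, create one child for each integer value of $\psi$ on $Y$, adding the corresponding equation to $H$. There are at most $9d^3\le L$ children, and they cover all solutions. Each has smaller $\dim Y$. Its relaxation is contained in $Q$, so its potential is at most $\Phi$.

**Step 3: round.** It remains to treat the case where we have found $y\in Y^*\cap\Gamma$. Find $p'\in Q$ such that
$$p=(\lambda,x)=\tfrac12(\bar p+p')$$
has $y(p)=y$.

Choose $v\in F$ minimizing $f(v)-\pi^\top v$. It suffices to find an integer $x^*\in[0,u]$ with
$$Ax^*=y-v,\qquad \bar c^\top x^*\le\bar c^\top x.\tag{12}$$
Indeed, (12) gives
$$f(v)+c^\top x^*=(f(v)-\pi^\top v)+\pi^\top y+\bar c^\top x^*\le\tau(p).$$
Since $P$ is down-closed, $(v,x^*)$ is then a solution.

Consider the polytope
$$\mathcal D=\Bigl\{x+q^{-1}z^0+\sum_{k=1}^r\alpha_kz^k:\ |\alpha_k|\le q^{-2}\Bigr\}.$$
Each witness $p^k$ has weight $1/(2r+2)\ge1/q$ in $p$, so $\mathcal D\subseteq[0,u]$. By (7), every $x'\in\mathcal D$ satisfies
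$$\bar c^\top x'\le\bar c^\top x-\frac\beta q+\frac{d\beta}{q^2}\le\bar c^\top x-\frac\beta{2q}.\tag{13}$$
By the choice of the $z^k$,
$$A\mathcal D\supseteq Ax+\tfrac12q^{-2}Z\supseteq Ax+2\varepsilon Z.$$

To make room for the reserve, use the affine map
$$\Theta(x')_i=o_i+(1-\mu_i/u_i)\,x'_i.$$
It maps $[0,u]$ to $[o,\,o+u-\mu]$ and moves coordinate $i$ by at most $\mu_i$. By (10),
$$(Ax+\varepsilon Z)+\varepsilon Z\subseteq A\mathcal D\subseteq A\Theta(\mathcal D)+\varepsilon Z.$$
These sets are compact and convex. Comparing support functions, we may cancel $\varepsilon Z$ and obtain
$$Ax+\varepsilon Z\subseteq A\Theta(\mathcal D).$$

By (5), $y-v-Ax=\sum_{v'}\lambda_{v'}(v'-v)\in\varepsilon Z$. So some point of $\Theta(\mathcal D)$ is feasible for the linear program
$$\min\{\bar c^\top x':\ Ax'=y-v,\ o\le x'\le o+u-\mu\}.$$
Since $\mu$ is supported on cheap indices, (13) bounds the optimum by
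$$\bar c^\top x-\frac\beta{2q}+\frac{\rho\beta}{s_0}.$$

An optimal vertex has at most $d$ fractional coordinates. Round each in a direction that does not increase the $\bar c$-cost, obtaining $\hat x$. The error $w=y-v-A\hat x$ lies in $dC$. It also lies in $\Lambda$, because $y\in F+\Lambda=v+\Lambda$.

Take $o'$ from (11), and set $x^*=\hat x-o+o'$. This is an integer vector in $[0,u]$ with $Ax^*=y-v$. Moreover,
$$\bar c^\top x^*\le\bar c^\top x-\frac\beta{2q}+\frac{2\rho\beta}{s_0}\le\bar c^\top x,$$
since $\rho/s_0=2/(\kappa q^3)$. This proves (12). ∎

## 8. Proof of Theorem A

Starting from the root, process each node with nonempty relaxation by the first applicable rule.

1. If it is not localized, **split** it (Lemma 4).
2. If $R_0\ge2$, **freeze** (Lemma 6).
3. If $J_0$ has a small character, **freeze and lift** (Lemmas 6 and 7).
4. Otherwise, **round or slice** (Lemma 8).

If a solution is found, convert it into a solution of the root and stop. If no nodes remain, report infeasibility. Every replacement is valid, so it remains to verify (4) and bound the running time.

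### The invariant

At the root, $\Psi\le N$ and $|F+U|\le N$, so (4) holds and $\Phi\le N^6$. Consider a node whose proper ancestors satisfy (4). Suppose its path contains $t$ freezing steps, of which $e$ include a lift. Admissibility gives $e<m$, so $(3L)^e\le N^{1/2}$.

Rules 1 and 4 preserve $\Psi$. Rule 2 at least halves it, and Rule 3 multiplies it by at most $3L$. Hence
$$1\le\Psi\le N\,(3L)^e\,2^{-(t-e)}.$$
It follows that $t\le m+\frac32\log N\le2\log N\le q/2$. Also,
$$\Phi\le N^6\,4^t(3L)^{6e}\le N^{13},$$
so $|F+U|\le N^7$. This proves (4) by induction.

### The size of the tree

At the root, $\dim Y\le m$. Only a lift can increase this dimension, and by at most one. Each slicing step decreases it. So the number $k$ of slicing steps on any path is at most $d$.

Give each node the weight
$$\Phi^*=\frac{\Phi}{4^t(3L)^{6e}L^k}.$$
By Lemmas 4, 6, 7 and 8, the weights of the children of a node sum to at most its own weight. The root has weight at most $N^6$. Every node has $\Phi\ge1$, and hence weight at least $N^{-4}N^{-3}N^{-1}=N^{-8}$. Therefore each level of the tree has at most $N^{14}$ nodes.

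Each split strictly decreases $|F|$, and only freezing can increase it. So a stretch of a path without freezing contains at most $N^7$ splits. The depth is $O(qN^7)$, and the tree has $N^{O(1)}$ nodes.

### Encoding lengths

Each added coordinate, in both $A$ and $F$, has a common denominator at most $(m\Delta)^m$. Offset coordinates have absolute value at most $1+\Delta\|u\|_1$, for the original $u$. Offset costs are costs of partial integer assignments. So these numbers, and all points $(v+Ax,\,f(v)+c^\top x)$ with integer $x\in[0,u]$, have encoding length $\mathsf S^{O(1)}$.

The only other data passed to children are the equations of $H$. Let $\nu$ bound $\varphi$, the encoding lengths just listed, and the length of each current equation.

The polytope $Y$ is obtained by intersecting the convex hull of the points above with the constraints from $H$ and $P$, and then projecting. This takes place in dimension at most $d$. By the standard relation between vertex and facet complexity [GLS, Section 6.2], its vertices have encoding length $d^{O(1)}\nu$.

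At a slicing step, choose affinely independent vertices $y^0,\dots,y^{\dim Y}$ of $Y$ and an offset $v$. By Cramer's rule in a column basis, there is a positive integer $M$ of length $d^{O(1)}\nu$ with $M(y^i-v)\in\Lambda$ for all $i$. For any $\gamma\in\Gamma$, the point $\gamma+M(y^i-\gamma)$ then lies in $\Gamma$. Hence $M\psi(y^i)$ is an integer.

Subtract from $\psi$ the integer value defining the slice. Its values at the $y^i$ are now multiples of $1/M$ of absolute value at most $9d^3$. By interpolation, the new equation can be written with length $d^{O(1)}\nu$.

There are at most $d$ slicing steps on a path, so all equations have length
$$d^{O(d)}\mathsf S^{O(1)}\le(N\mathsf S)^{O(1)}.$$
Thus every node is processed fast. The total time is $(N\mathsf S)^{O(1)}=T(m,\Delta)\,\mathsf S^{O(1)}$. ∎

## 9. Proofs of the corollaries

In each optimization problem below, the best objective value for a fixed feasible integer $x$ is a rational number of polynomial length. Binary search on a threshold $\gamma$ therefore finds an exact optimum with polynomially many calls to Theorem A.

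**Corollary B.** For (1), use $P=\{(y,\tau):y=b,\ \tau\le\gamma\}$. For the mixed-integer program, use
$$P=\{(y,\tau):\ \exists z\in\hat P\text{ with }y+\hat Wz=b,\ \tau+\hat c^\top z\le\gamma\}.$$
This polyhedron is down-closed, has polynomial facet complexity, and can be separated by linear programming. ∎

**Corollary C.** Corollary B with $\Delta=O(1)$ contradicts the ILP Hypothesis for every $\varepsilon<1$. In each listed problem, the variables are binary. The $m$ distances, signed set sums or coverage counts are affine functions of $Wx$ for a matrix $W$ with $m$ rows and entries in $\{0,\pm1\}$. Their bounds, together with the cost threshold, define $P$. ∎

**Corollary D.** Let
$$\mathcal E=\operatorname{conv}\{(y,g(y)):y\in\mathcal B,\ g(y)<\infty\}+\bigl(\{0\}\times\mathbb R_{\ge0}\bigr).$$
This polyhedron has polynomial vertex complexity. We can minimize $\pi^\top y+\pi_0\tau$ over it as follows.

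- If $\pi_0>0$, call the oracle with $\pi/\pi_0$.
- If $\pi_0=0$, call it with a sufficiently large multiple of $\pi$. A multiplier of polynomial length suffices.
- If $\pi_0<0$, the problem is unbounded unless $\mathcal E$ is empty, which one oracle call decides.

By (T1), we can therefore separate over $\mathcal E$. For $y\in\mathcal B$, convexity of $g$ gives $(y,\tau)\in\mathcal E$ if and only if $\tau\ge g(y)$. Apply Theorem A to
$$P=\{(y,\tau):(y,\gamma-\tau)\in\mathcal E\}.\qquad∎$$

## References

- [Awe] B. Awerbuch. Complexity of network synchronization. *J. ACM* 32, 1985.
- [Ban] W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. *Math. Ann.* 296, 1993.
- [CMZ1] L. Chen, Y. Mao, G. Zhang. Bounded integer programming in almost $N^{2d}$ time. arXiv:2610.25955.
- [CMZ2] L. Chen, Y. Mao, G. Zhang. Even faster algorithms for bounded integer programming. arXiv:2611.24386.
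- [DLRV] D. Dadush, A. Léonard, L. Rohwedder, J. Verschae. Optimizing low dimensional functions over the integers. IPCO 2023; arXiv:2303.02474.
- [DRW] A. Dhar, T. Randolph, K. Węgrzycki. Integer programming with polyhedral constraints on the image. arXiv:2611.17311.
- [EW] F. Eisenbrand, R. Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. *ACM Trans. Algorithms* 16, 2020.
- [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
- [Gom] R. Gomory. Some polyhedra related to combinatorial problems. *Linear Algebra Appl.* 2, 1969.
- [JR] K. Jansen, L. Rohwedder. On integer programming, discrepancy, and convolution. *Math. Oper. Res.* 48, 2023.
- [Kan] R. Kannan. Minkowski's convex body theorem and integer programming. *Math. Oper. Res.* 12, 1987.
- [Kou] M. Koutecký et al. 4-block integer programming is in FPT. arXiv:2609.26746.
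- [KPW] D. Knop, M. Pilipczuk, M. Wrochna. Tight complexity lower bounds for integer linear programming with few constraints. *ACM Trans. Comput. Theory* 12, 2020.
- [Len] H. W. Lenstra, Jr. Integer programming with a fixed number of variables. *Math. Oper. Res.* 8, 1983.
- [Lig] K. Ligthart. Value functions of separable convex integer programs are periodically convex. arXiv:2606.30330.
- [RW] L. Rohwedder, K. Węgrzycki. Fine-grained equivalence for problems related to integer linear programming. ITCS 2025; arXiv:2409.03675.
- [TV] T. Tao, V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.
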